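\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{An Existence Theorem for Embedded Weingarten Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_0$ be a $C^1$ function with $f_0(0)>0$ and $f_0'(0)\geq 0$. We construct polynomials $f$, arbitrarily $C^1$-close to $f_0$, and embedded real-analytic tori in $\R^3$ whose principal curvatures satisfy $\kappa_1=f(\kappa_2)$ and $f'(\kappa_2)>0$. These tori are neither tubes nor surfaces of revolution. This gives a negative answer, for embedded surfaces of genus one, to a question in Yau's Problem 58. It also shows that Alexandrov's theorem fails for a $C^1$-dense set of the hyperbolic Weingarten relations that admit a circular cylinder.
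\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

Which closed surfaces in $\R^3$ have functionally dependent principal curvatures? Two classical theorems force such a surface to be symmetric. One requires the surface to be an analytic sphere. The other requires the surface to be embedded and the relation to be elliptic. For embedded analytic tori, where ellipticity is impossible, the standard examples are all swept out by circles. We show here that there are others.

\subsection{The Weingarten Equation}
A surface in $\R^3$ with mean curvature $H$ and Gauss curvature $K$ is a \emph{Weingarten surface} if $dH\wedge dK=0$. We will deal with surfaces without umbilics, whose principal curvatures $\kappa_1>\kappa_2$ satisfy
\begin{equation}\label{W}
\kappa_1=f(\kappa_2).
\end{equation}
Closed embedded surfaces are oriented by the inward normal. Written for a local graph, \eqref{W} is a fully nonlinear equation of second order. It is elliptic where $f'<0$ and hyperbolic where $f'>0$. If $f(0)>0$, it is solved by the circular cylinder of radius $1/f(0)$.

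\subsection{Closed Weingarten Surfaces}
The classical closed analytic examples, described in Hopf's lectures \cite{Hopf}, are of two kinds:
\begin{itemize}
\item surfaces of revolution, whose curvatures depend on a single variable;
\item tubes of constant radius around closed curves, which have a constant principal curvature.
\end{itemize}
Smooth examples are easily assembled from pieces of these, so analyticity is the natural hypothesis for a classification. Voss \cite{Voss} proved that every analytic Weingarten sphere is a surface of revolution. In Problem 58 of his list \cite{Yau}, Yau recalls this theorem and asks whether a compact analytic Weingarten surface of positive genus has to be a torus of one of the two kinds above.

If self-intersections are allowed, the answer is negative, by the constant mean curvature surfaces of Wente \cite{Wente} and Kapouleas \cite{Kap}. No construction of this type can give an embedded surface, since Alexandrov \cite{Ale} showed that a closed embedded surface satisfying an elliptic relation is a round sphere. Two other questions in Problem 58, on the relation $\kappa_1=c\kappa_2^3$ and on slopes at umbilics, have been answered by Fern\'andez and Mira \cite{FM} and by Cheng \cite{Cheng}. Outside the elliptic class we also mention the local theory of van-Brunt and Grant \cite{vBG} and the rotational examples in \cite{KS,Lopez,BFH}. As far as we know, it has remained open whether tubes and tori of revolution are the only \emph{embedded} analytic Weingarten tori, and whether any embedded torus satisfies a hyperbolic relation \eqref{W}.

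\subsection{Main Results}

\begin{theorem}\label{Main}
Let $I$ be a compact interval with $0$ in its interior, and let $f_0\in C^1(I)$ satisfy $f_0(0)>0$ and $f_0'(0)\geq0$. For every $\eta>0$ there are a real polynomial $f$ with $\|f-f_0\|_{C^1(I)}<\eta$ and an embedded real-analytic torus $\Sigma\subset\R^3$ with the following properties.
\begin{itemize}
\item At every point of $\Sigma$ we have $\kappa_1>|\kappa_2|$, $\kappa_2\in I$, and
\[\kappa_1=f(\kappa_2),\qquad f'(\kappa_2)>0.\]
\item $\Sigma$ is neither a tube nor a surface of revolution.
\end{itemize}
\end{theorem}

\begin{remark}
The sign condition on $f_0'$ cannot be removed. If $f_0'<0$ on $I$, then every nearby relation is elliptic, and Alexandrov's theorem excludes such a torus.
\end{remark}

\begin{remark}
The tori are strictly mean convex and have no umbilics. Their symmetry groups are finite, since an infinite compact group of Euclidean motions contains all rotations about some axis.
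\end{remark}

\begin{remark}
The theorem applies to $\kappa_1=c\kappa_2+1$ for every $c\geq0$, and to $\kappa_1^2+\kappa_2^2=1$ near $\kappa_2=0$. It gives tori for nearby relations, and says nothing about $f_0$ itself. In particular it does not decide whether the round sphere is the only closed surface on which $\kappa_1^2+\kappa_2^2$ is constant \cite[Question 1.3]{BFH}.
\end{remark}

\subsection{Main Ideas}
The tori are long, thin, slightly corrugated cylinders bent into a circle. There are three issues.

\subsubsection{Bending by resonance}
A thin torus is modeled by the equation
\[u_{\theta\theta}+u=g(u_{zz}+\mu\cos\theta),\]
where $\mu$ measures the curvature of the core circle. If $g$ is affine and nonconstant, integration against $\cos\theta$ gives $\mu=0$. Bending must therefore be a nonlinear effect. For $g'=3/4$, the linear waves $e^{i(j\theta-lz)}$ satisfy $j^2-\frac34l^2=1$, which has the solutions $(1,0)$, $(2,2)$ and $(7,8)$. Since $4\cdot(2,2)-(7,8)=(1,0)$, a helicoidal corrugation of type $(2,2)$ couples the wave $(7,8)$ to the bending. We tune this coupling so that the first-order obstruction vanishes.

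\subsubsection{Recovering the relation from the solution}
We do not prescribe $g$. We prescribe the linearized equation at a helicoidal solution, through a trigonometric polynomial with four free coefficients, and then recover $g$ as the analytic relation between two functions with the same level sets. The nondegeneracy conditions become short computations in perturbation theory.

\subsubsection{Small divisors}
It remains to solve a fully nonlinear wave equation on a torus. We use a Newton scheme with auxiliary parameters and an approximate inverse, following Moser \cite{Moser} and Zehnder \cite{Zehnder}, and we include the characteristic coordinates among the unknowns. For the straightening of characteristics in linear problems, see \cite{BFPT,CS}. The two rotation numbers are chosen badly approximable, as in Bambusi's treatment of semilinear equations \cite{Bambusi}. Laplace's classical factorization of a hyperbolic operator then reduces the linear problem to a bounded Fredholm operator, whose invertibility is an open condition.

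\subsection{Organization of the Paper}
Section \ref{Helicoidal} derives the model equation and selects the helicoidal solution. Section \ref{Linear} inverts the linearized problem. Section \ref{Newton} contains the iteration and the proof of Theorem \ref{Main}. A fact about continued fractions is recorded in the appendix. Throughout, $\av{\cdot}$ denotes the mean value of a periodic function.

\section{Facts about Helicoidal Solutions}\label{Helicoidal}

The goal of this section is Proposition \ref{Base}, which provides the solution that we will bend.

\subsection{The Model Equation}
Fix $\tau>0$. Let $\Gamma(s)$ be a circle of curvature $\eps\tau^2\mu$, parametrized by arclength, with inward normal $\mathbf n$ and binormal $\mathbf b$. Put $z=\tau s$ and consider the surface
\begin{equation}\label{Graph}
\Gamma(s)+\big(1+\eps u(\theta,z)\big)\big(\cos\theta\,\mathbf n(s)+\sin\theta\,\mathbf b\big).
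\end{equation}
Its shape operator in the coordinates $(\theta,s)$ is an analytic function of $\theta$, $\eps\mu$ and the $2$-jet of $\eps u$. At $\eps=0$ it equals $S=\operatorname{diag}(1,0)$, whose eigenvalues are simple. For $\mu=0$ its $\eps$-derivative at $\eps=0$ is $-\operatorname{Hess}_{\theta,s}u-uS^2$. For $u=0$ we have a standard torus, with principal curvatures $1$ and $-\eps\tau^2\mu\cos\theta+O(\eps^2)$. Hence
\begin{equation}\label{PQ}
\begin{aligned}
\kappa_1&=1-\eps P, & P&=u_{\theta\theta}+u+O(\eps),\\
\kappa_2&=-\eps\tau^2Q, & Q&=u_{zz}+\mu\cos\theta+O(\eps).
\end{aligned}
\end{equation}
On any bounded complex set of values of $\theta$, $\mu$ and the $2$-jet of $u$, the functions $P,Q$ are holomorphic for small $\eps$, and the errors are uniform. They are invariant under $(\theta,z)\mapsto(-\theta,-z)$, which is induced by a half-turn of $\R^3$.

From now on we use the variables $y=(\theta,\phi)$, where $\phi=\theta-z$, and we take $u$ to be a function on
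\[\T=(\R/2\pi\Z)\times(\R/\pi\Z).\]
The Fourier modes on $\T$ are indexed by $k=(m,l)\in\Z\times2\Z$. The words \emph{even} and \emph{odd} refer to $y\mapsto-y$. At $\eps=0$, the relation $P=g(Q)$ reads
\begin{equation}\label{Model}
(\partial_\theta+\partial_\phi)^2u+u-g(u_{\phi\phi}+\mu\cos\theta)=0.
\end{equation}

\subsection{A Family of Solutions}
For small $a=(a_0,a_4,a_6,a_8)\in\R^4$, set
\[n(\phi)=4+a_0+a_4\cos4\phi+a_6\cos6\phi+a_8\cos8\phi,\qquad \nu=\sqrt{n^2-n},\]
and let $\bar n=\av n=4+a_0$, $\bar\nu=\av\nu$ and $\omega_\pm=\bar n\pm\bar\nu$. Let $\mathcal H(a)$ be the lowest eigenvalue of $-\partial_\phi^2-n$ on odd $\pi$-periodic functions. It is simple, with eigenfunction $\sin2\phi$ at $a=0$. Thus $\mathcal H$ is analytic and
\begin{equation}\label{Hill}
\mathcal H(a)=-a_0+\tfrac12a_4+O(|a|^2).
\end{equation}

\begin{lemma}\label{Recover}
If $a$ is small and $\mathcal H(a)=0$, there are an even $\pi$-periodic entire function $U(\phi)$ and a holomorphic function $g$ on $\{|Q|<5\}$, both real and depending analytically on $a$, such that
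\[U''+U=g(U''),\qquad g'(U'')=1-\frac1n.\]
As $a\to0$, we have $U''\to2\cos2\phi$ and $g'\to3/4$ locally uniformly.
\end{lemma}

\begin{proof}
Let $Y''+nY=0$, $Y(0)=0$, $Y'(0)=2$. Then $Y$ is odd and entire, and it is $\pi$-periodic because $\mathcal H(a)=0$. Put $U=\int_0^\phi Y$. An even $\pi$-periodic entire function is an entire function of $\zeta=\cos2\phi$, so $U''=q_1(\zeta)$ and $U''+U=q_2(\zeta)$. As $a\to0$, we have $q_1\to2\zeta$ and $q_2\to(3\zeta+1)/2$ locally uniformly. By Rouch\'e's theorem on $|\zeta|\leq3$, the function $q_1$ has a holomorphic inverse on $|Q|<5$. Take $g=q_2\circ q_1^{-1}$. Differentiating $U''+U=g(U'')$ gives $(1-n)Y=-g'(U'')\,nY$.
\end{proof}

\begin{remark}
The point is that $g$ stays analytic at the extreme values of $U''$, because evenness removes the half-integer powers. The same mechanism is used for Poisson-commuting analytic functions in \cite[Section 4.1]{EHSX}.
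\end{remark}

Thus $u=U(\phi)$ solves \eqref{Model} with $\mu=0$. The linearization of \eqref{Model} at $U$ is $n^{-1}L$, where
\[Lv=v_{\phi\phi}+n\,(2v_{\theta\phi}+v_{\theta\theta}+v).\]
Its characteristic directions are $\partial_\phi+(n\pm\nu)\partial_\theta$, with mean slopes $\omega_\pm$. On functions $e^{im\theta}v(\phi)$ it acts by
\[L_mv=v''+n\,\big(2imv'+(1-m^2)v\big).\]

We next introduce the function that will measure the obstruction to bending. For $0<|a_0|<1$, the equation
\begin{equation}\label{Psi}
-\tfrac i2\psi'+n\psi=1
\end{equation}
has a unique $\pi$-periodic solution. Indeed, let $\chi=\int_0^\phi(n-\bar n)$ and write $e^{2i\chi}=\sum_{j\in\Z}\gamma_je^{2ij\phi}$. The $\gamma_j$ are real since $\chi$ is odd, and
\[\psi=e^{-2i\chi}\sum_j\frac{\gamma_je^{2ij\phi}}{j+\bar n},\qquad \av\psi=\sum_j\frac{\gamma_j^2}{j+\bar n}.\]
We define
\begin{equation}\label{LambdaDef}
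\Lambda(a)=a_0\big(1-\av\psi\big)=a_0\Big(1-\sum_{j\neq-4}\frac{\gamma_j^2}{j+\bar n}\Big)-\gamma_{-4}^2.
\end{equation}
The last expression is real-analytic in a full neighborhood of $a=0$. At $a=0$ we have $\gamma_0=1$ and all other $\gamma_j$ vanish, while $\gamma_{-4}=-a_8/8+O(|a|^2)$. Hence
\begin{equation}\label{LambdaExp}
\Lambda(a)=\tfrac34a_0-\tfrac1{64}a_8^2+a_0\,O(|a|)+O(|a|^3).
\end{equation}

\subsection{The Choice of the Coefficients}
For $k=(m,l)\in\Z\times2\Z$, put $|k|=|m|+|l|$ and $d_\pm(k)=l+\omega_\pm m$.

\begin{proposition}\label{Base}
There are points $a^*$, arbitrarily close to $0$, at which the following hold.
\begin{enumerate}
\item[(i)] $\mathcal H=\Lambda=0$, $a_0^*\neq0$, and $(\mathcal H,\omega_+,\omega_-,\Lambda)$ are local coordinates on $\R^4$.
\item[(ii)] If $v$ is smooth and even on $\T$, $\lambda\in\C$, and $Lv+\lambda n\cos\theta=0$, then $\lambda=0$ and $v$ is a multiple of $\cos\theta$.
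\item[(iii)] $d_\pm(k)\neq0$ for $k\neq0$, and $\liminf_{|k|\to\infty}|d_+(k)d_-(k)|>17/4$.
\end{enumerate}
\end{proposition}

By \eqref{Hill} and \eqref{LambdaExp}, the set $\{\mathcal H=\Lambda=0\}$ is, near $0$, an analytic graph $\mathcal M$ over a disc in the $(a_6,a_8)$-plane. Writing $\varrho=|(a_6,a_8)|$, we have
\begin{equation}\label{OnM}
a_0=\tfrac1{48}a_8^2+O(\varrho^3),\qquad a_4=O(\varrho^2)\qquad\text{on }\mathcal M.
\end{equation}
For $m\geq2$, let $\Delta_m(a)$ be the determinant of the monodromy matrix of $L_m$ over $[0,\pi]$ minus the identity. It vanishes exactly when $L_m$ has a nonzero $\pi$-periodic solution. Let $\Delta_0(a)=v'(\pi/2)$, where $L_0v=0$, $v(0)=1$, $v'(0)=0$. It vanishes exactly when $L_0$ has a nonzero even $\pi$-periodic solution. Finally, put $\Delta_1(a)=a_0$. All these functions are analytic.

\begin{lemma}\label{NotZero}
None of the functions $\Delta_m$, $m\geq0$, vanishes identically on $\mathcal M$.
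\end{lemma}

\begin{proof}
For $m=1$ this follows from \eqref{OnM}, so fix $m\neq1$. We have
\[-L_me^{il\phi}=\big(d(l)+(n-4)q(l)\big)e^{il\phi},\]
where $q(l)=2ml+m^2-1$ and $d(l)=l^2+4q(l)$. If $d$ has no zero in $2\Z$, then $\Delta_m(0)\neq0$. Otherwise both of its zeros $l,l'$ lie in $2\Z$, since
\[l+l'=-8m,\qquad ll'=4(m^2-1),\qquad (l-l')^2=16(3m^2+1).\]
Note that $|l-l'|=4$ if $m=0$, and $|l-l'|>12$ if $m\geq2$.

Restrict to the curve $a_6=\delta$, $a_8=0$ in $\mathcal M$, on which $a_0=O(\delta^3)$ and $a_4=O(\delta^2)$. For small $\delta$, the operator $-L_m$ compressed to the modes other than $l,l'$ is invertible from $H^2$ to $L^2$. The periodic kernel of $L_m$ is therefore isomorphic to the kernel of the $2\times2$ Schur complement on the modes $l,l'$. Using $q(l)=-l^2/4$, $q(l\pm6)=q(l)\pm12m$ and $d(l\pm6)=36\pm6(l-l')$, we find that its diagonal entry at $l$ is, up to $O(\delta^3)$,
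\[-\frac{\delta^2}4\,q(l)\sum_\pm\frac{q(l\pm6)}{d(l\pm6)}=\frac{\delta^2(ll')^2}{32\big((l-l')^2-36\big)}=\frac{(m^2-1)^2}{96m^2-40}\,\delta^2.\]
The same holds at $l'$. If $m\geq2$, the off-diagonal entries are $O(\delta^3)$ because $|l-l'|>12$. The matrix is then invertible for small $\delta\neq0$.

If $m=0$, the off-diagonal entries are $-a_4/2+O(\delta^3)$, and the reduction respects parity. The odd and even eigenvalues are $-\delta^2/40+a_4/2+O(\delta^3)$ and $-\delta^2/40-a_4/2+O(\delta^3)$, respectively. The first vanishes, since $\mathcal H=0$. The second is therefore $-\delta^2/20+O(\delta^3)$, which is nonzero for small $\delta\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Base}]
The function $\sqrt{n^2-n}$ has nonzero second derivative at $n=4$. Hence, on $\mathcal M$, the gradients of $\mathcal H$, $\bar\nu$ and $\Lambda$ with respect to $(a_4,a_6,a_8)$ are
\[(\tfrac12,0,0)+O(\varrho),\qquad c\,(0,a_6,a_8)+O(\varrho^2),\qquad (0,0,-\tfrac1{32}a_8)+O(\varrho^2),\]
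with $c\neq0$. Since $\bar n=4+a_0$, the Jacobian of $(\mathcal H,\omega_+,\omega_-,\Lambda)$ on $\mathcal M$ is $c'a_6a_8+O(\varrho^3)$ with $c'\neq0$. Thus there are open subsets of $\mathcal M$, arbitrarily close to $0$, on which this Jacobian does not vanish and which are parametrized analytically by $(\omega_+,\omega_-)$ in a rectangle.

By Lemma \ref{NotZero}, no $\Delta_m$ vanishes identically on such a rectangle. So only countably many $\omega_+$ satisfy $\Delta_m(\omega_+,\cdot)\equiv0$ for some $m$. For every other $\omega_+$, only countably many $\omega_-$ satisfy $\Delta_m(\omega_+,\omega_-)=0$ for some $m$. By Lemma \ref{CF}, we can therefore choose $a^*$ so that all $\Delta_m(a^*)\neq0$ and both numbers $\omega_\pm/2$ satisfy \eqref{Bad}. This gives (i).

For (ii), write $v=\sum e^{im\theta}v_m(\phi)$, so that $v_{-m}(\phi)=v_m(-\phi)$. The conditions $\Delta_m\neq0$ give $v_m=0$ for $m\neq\pm1$. The remaining equation $v_1''+2inv_1'+\lambda n/2=0$ says that $\lambda+4iv_1'$ solves the homogeneous version of \eqref{Psi}. Since $a_0^*\neq0$, this function vanishes. Taking the mean, we get $\lambda=0$, and then $v_1=v_{-1}$ is constant.

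For (iii), the numbers $\omega_\pm$ are irrational, so $d_\pm(k)\neq0$ for $k\ne0$. Suppose that $|k|\to\infty$ while $d_+d_-$ stays bounded. One factor is at least $c|k|$ in size, so the other tends to zero and $|m|\to\infty$. By \eqref{Bad} the small factor is eventually at least $0.62/|m|$ in size. Since $d_+-d_-=2\bar\nu m$, the large one has size $2\bar\nu|m|+o(1)$. The lower limit is thus at least $1.24\,\bar\nu$, and this tends to $1.24\sqrt{12}>4.29$ as $a^*\to0$.
\end{proof}

\section{Structure of the Linearized Problem}\label{Linear}

Fix a point $a^*$ from Proposition \ref{Base}, small enough that $|U''|<9/4$ on $\R$ and that \eqref{Mass} below holds. We parametrize $\{\mathcal H=0\}$ near $a^*$ by
\[p=(p_1,p_2,p_3)=\big(\omega_+(a)-\omega_+(a^*),\ \omega_-(a)-\omega_-(a^*),\ \Lambda(a)\big).\]
The functions $n_p,\nu_p,U_p,g_p$ extend holomorphically to small $p\in\C^3$. From now on, $\omega_\pm$ and $d_\pm$ are those of $a^*$.

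Let $F(y,J,p,\mu)$ be the left side of \eqref{Model} with $g=g_p$, where $J=(u,\nabla u,\nabla^2u)$. Fix a small complex neighborhood $\mathcal O$ of the compact set $\{(y,j^2U_0(y),0,0):y\in\T\}$ on which $|u_{\phi\phi}+\mu\cos\theta|<5/2$. We take it invariant under conjugation and under the reflection $(y,\nabla u)\mapsto(-y,-\nabla u)$.

\begin{definition}
A function $R(y,J,p,\mu)$ is \emph{admissible} if it is holomorphic on $\mathcal O$, real for real arguments, invariant under this reflection, and $|R|\leq1$.
\end{definition}

For admissible $R$ and small $t$, put $F^t=F+tR$. We will solve
\begin{equation}\label{Modified}
F^t(y,j^2u,p,\mu)+\lambda\cos\theta=0
\end{equation}
for $(u,p_1,p_2,\lambda)$ in terms of $\xi=(p_3,\mu,t)$. Constants may depend on $a^*$ and $\mathcal O$, but never on $R$.

\subsection{Characteristic Coordinates}
Near $u=U_0$, $p=\mu=t=0$, the second-order part of the linearization of $F^t$ can be written as
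\begin{equation}\label{Principal}
A\big(\partial_\phi^2+(c_++c_-)\partial_\theta\partial_\phi+c_+c_-\partial_\theta^2\big),
\end{equation}
where $A$ and $c_\pm$ are holomorphic in $(y,J,p,\mu,t)$. For $u=U_p$ and $\mu=t=0$ we have $A=1/n_p$ and $c_\pm=n_p\pm\nu_p$.

We look for a change of variables $y=\Phi(x)$ in which the characteristics are the integral curves of the constant vector fields
\[D_\pm=\partial_{x_2}+\omega_\pm\partial_{x_1}.\]
The unknown is $Z=(V,\Phi,p_1,p_2,\lambda)$, where $V=u\circ\Phi$ is an even function on $\T$ and $\Phi-\mathrm{id}$ is an odd periodic map. By the chain rule, $J=(j^2u)\circ\Phi$ is a rational function of the $2$-jets of $V$ and $\Phi$. We use this formula to define $J$ for complex $Z$ as well, so that no composition of unknown functions occurs. The system to be solved is $E(Z,\xi)=0$, where $E$ has the three even components
\begin{gather*}
E_0=F^t(\Phi,J,p,\mu)+\lambda\cos\Phi_1,\\
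E_\pm=S_\pm-c_\pm(\Phi,J,p,\mu,t),\qquad S_\pm=\frac{D_\pm\Phi_1}{D_\pm\Phi_2}.
\end{gather*}

For $\mu=t=0$ there is an explicit solution $Z_{p_3}$. Take $p=(0,0,p_3)$ and $\lambda=0$, let $\Phi_2(x_2)$ be the inverse of $\phi\mapsto\bar\nu^{-1}\int_0^\phi\nu_p$, and put
\begin{equation}\label{Explicit}
\Phi_1=x_1-\bar nx_2+\int_0^{\Phi_2}n_p,\qquad V=U_p(\Phi_2).
\end{equation}
Indeed, $\Phi-\mathrm{id}$ is odd and periodic, and $D_\pm\Phi_1=\pm\bar\nu+n_p\Phi_2'=(n_p\pm\nu_p)\Phi_2'$. We write $Z_*$ for this solution at $p_3=0$, and call $(Z,\xi)=(Z_*,0)$ the \emph{base point}.

We work with the norms
\[\|w\|_{\sigma,j}=\sum_k|\hat w(k)|(1+|k|)^je^{\sigma|k|},\qquad \|w\|_\sigma=\|w\|_{\sigma,0}.\]
They are submultiplicative, and $\|w\|_{\sigma-\delta,j}\leq C_j\delta^{-j}\|w\|_\sigma$ for $0<\delta<1$. Let $\mathcal A_\sigma$ be the space with norm $\|\cdot\|_\sigma$, and $\mathcal A_\sigma^e$ its even part. Fix $\sigma_0>0$ so small that the data at the base point, and $Z_{p_3}$ for small $p_3$, are holomorphic well beyond the strip $|\operatorname{Im}x_i|\leq2\sigma_0$. We always take $\sigma\in[\sigma_0/2,\sigma_0]$, and we set
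\[\mathcal B_\sigma(r)=\{(Z,\xi):\ \|Z-Z_*\|_{\sigma,5}<r,\ |\xi|<r\}.\]

By a \emph{local coefficient} we mean a function of $x$, of the $2$-jets of $V$ and $\Phi-\mathrm{id}$, and of the parameters, which is holomorphic and bounded, uniformly in $R$, near the values taken at the base point. Examples are $E_0$, $E_\pm$, $A^{\pm1}$ and $c_\pm$. Only finitely many will occur. Expand one of them in powers of the deviation from the base point. For $\sigma_0$ small, Cauchy's estimates bound the Taylor coefficients geometrically in $\|\cdot\|_{\sigma_0,3}$. Hence there is $r_0>0$ such that each local coefficient is a holomorphic map on $\mathcal B_\sigma(2r_0)$, bounded in $\|\cdot\|_{\sigma,3}$ uniformly in $\sigma$ and $R$. Its first and second differentials are then uniformly bounded on $\mathcal B_\sigma(r_0)$.

\subsection{The Normal Form}
As with Alinhac's good unknown \cite{Alinhac}, we write a variation of $Z$ as
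\begin{equation}\label{Variation}
\dot Z=(v+XV,\ X\Phi,\ \dot p,\ \dot\lambda),\qquad X=X_+D_++X_-D_-,
\end{equation}
with $v$ even, $X_\pm$ odd and $\dot p=(\dot p_1,\dot p_2)$. The functions $E_0$ and $c_\pm$ transform as scalars under a change of the variable $x$. Moreover,
\[D_\pm(X\Phi)=X(D_\pm\Phi)+(D_\pm X_+)D_+\Phi+(D_\pm X_-)D_-\Phi.\]
It follows that
\begin{equation}\label{dE}
\begin{aligned}
dE_0[\dot Z]&=XE_0+\mathcal Lv+\partial_pF^t\cdot\dot p+\dot\lambda\cos\Phi_1,\\
dE_\pm[\dot Z]&=XE_\pm+b_\pm D_\pm X_\mp-\ell_\pm v-\partial_pc_\pm\cdot\dot p.
\end{aligned}
\end{equation}
Here $\mathcal L$ and $\ell_\pm$ are the linearizations of $F^t$ and $c_\pm$ with respect to $u$, written in the variable $x$, and
\[b_\pm=(S_\mp-S_\pm)\frac{D_\mp\Phi_2}{D_\pm\Phi_2}.\]
At the base point $b_\pm=\mp2\nu(\Phi_2)\neq0$. The formulas \eqref{dE} are identities between jets, so they also hold for complex $Z$.

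Let $\widetilde{\mathcal L}$ be obtained from $\mathcal L$ by replacing $c_\pm$ with $S_\pm$ in \eqref{Principal}. Then each coefficient of $\mathcal L-\widetilde{\mathcal L}$ is a combination of $E_+$ and $E_-$ with local coefficients. Since $D_\pm=(D_\pm\Phi_2)(\partial_\phi+S_\pm\partial_\theta)$, we have
\[\widetilde{\mathcal L}=\rho\,(D_+D_-+B_+D_++B_-D_-+B_0),\qquad \rho=\frac A{D_+\Phi_2\,D_-\Phi_2},\]
with local coefficients $B_\pm,B_0$. This operator commutes with $x\mapsto-x$, so $\rho,B_0$ are even and $B_\pm$ are odd. In particular $\av{B_\pm}=0$.

By Proposition \ref{Base}(iii),
\begin{equation}\label{Divisors}
|d_\pm(k)|\geq\frac c{|k|},\qquad \max_\pm|d_\pm(k)|\geq c|k|\qquad(k\neq0).
\end{equation}
Let $D_\pm^{-1}$ be the Fourier multiplier $1/(id_\pm(k))$, set equal to zero at $k=0$. It loses one derivative and reverses parity. Define the even functions
\begin{gather*}
\alpha=D_-^{-1}B_+,\qquad \beta=D_+^{-1}B_-,\\
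G=e^{\beta-\alpha},\qquad h=G\,(B_0-D_+B_+-B_+B_-).
\end{gather*}
They are bounded and Lipschitz in $\|\cdot\|_{\sigma,2}$ on $\mathcal B_\sigma(r_0)$. Since $e^{-\beta}D_+GD_-e^\alpha=(D_++B_-)(D_-+B_+)$, we obtain
\begin{equation}\label{Normal}
\widetilde{\mathcal L}=\rho e^{-\beta}\,(D_+GD_-+h)\,e^\alpha.
\end{equation}

Let $\mathfrak m$ be the value of $\av{h/G}=\av{B_0-B_+B_-}$ at the base point. This expression involves no small divisors. As $a^*\to0$, the map \eqref{Explicit} tends to the identity in $C^2$, so $B_\pm\to0$ and $B_0\to4$ uniformly. We may therefore require that
\begin{equation}\label{Mass}
|\mathfrak m|<17/4.
\end{equation}

\begin{lemma}\label{Fredholm}
The operator $T_G=D_-^{-1}G^{-1}D_+^{-1}$ is linear in $G^{-1}$ and bounded on $\mathcal A_\sigma$, with norm at most $C\|G^{-1}\|_{\sigma,2}$. At the base point, $I+T_Gh$ is a Fredholm operator of index zero on $\mathcal A^e_\sigma$.
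\end{lemma}

\begin{proof}
For $k,k'\neq0$ and $j=k-k'$, the $(k,k')$ matrix entry of $T_G$ is $-\widehat{G^{-1}}(j)/(d_-(k)d_+(k'))$. The first assertion thus follows from
\[|d_-(k)\,d_+(k')|\geq c\,(1+|j|)^{-2}.\]
To prove this, fix a large constant $C_1$. If $|k|\leq C_1|j|$, apply the first bound in \eqref{Divisors} to both factors. If $|k|>C_1|j|$, the second bound shows that one of $|d_-(k)|$, $|d_+(k')|$ is at least $c|k|/2$, and the first shows that the other is at least $c/(2|k|)$.

For the second assertion, write $\equiv$ for equality modulo compact operators. All the matrices below have entries bounded by a sequence in $j=k-k'$ that is summable against $e^{\sigma|j|}$. Such a matrix is compact if its entries tend to zero as $k\to\infty$ for each fixed $j$.

Let $M(k)=-1/(d_+(k)d_-(k))$ and $M(0)=0$. This is a bounded multiplier. Split it as $M=M_-+M_+$, where $M_-$ is the restriction of $M$ to $\{|d_-|\leq|d_+|\}$. Fix $j$ and let $k\to\infty$. If $|d_+(k)|\geq c|k|$, then $d_+(k')/d_+(k)\to1$, while $M_+(k)$ and $M_+(k')$ tend to zero. The case $|d_-(k)|\geq c|k|$ is symmetric. In both cases
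\[-\frac1{d_-(k)d_+(k')}-M_-(k)-M_+(k')\to0,\]
so that $T_G\equiv M_-G^{-1}+G^{-1}M_+$.

Next, $M(k)M(k-j)\to0$ for each fixed $j\neq0$. Indeed, along a sequence on which $M(k)$ stays away from zero, one of $d_\pm(k)$ tends to zero and the other to infinity, after passing to a subsequence. Since $d_\pm(j)\neq0$, this forces $M(k-j)\to0$. Choose multipliers $N_\pm$ with $N_\pm^2=M_\pm$. For any $w\in\mathcal A_\sigma$ it follows that
\[N_\pm wN_\pm\equiv\av wM_\pm,\qquad N_\pm wN_\mp\equiv0.\]
Now put
\[\mathsf Y=\begin{pmatrix}N_-&G^{-1}N_+\end{pmatrix},\qquad \mathsf Y'=\begin{pmatrix}N_-\,h/G\\ N_+\,h\end{pmatrix}.\]
Then $\mathsf Y\mathsf Y'\equiv T_Gh$ and $\mathsf Y'\mathsf Y\equiv\mathfrak m\operatorname{diag}(M_-,M_+)$. The two products have the same essential spectral radius. It is at most $|\mathfrak m|\limsup|M(k)|$, which is less than $1$ by Proposition \ref{Base}(iii) and \eqref{Mass}. Hence $I+sT_Gh$ is Fredholm for $0\leq s\leq1$. These operators preserve parity, so their restrictions to $\mathcal A_\sigma^e$ are Fredholm, and the index is zero by homotopy.
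\end{proof}

\subsection{The Approximate Inverse}

\begin{proposition}\label{Inverse}
There is $r_1\in(0,r_0)$ with the following property. For $(Z,\xi)\in\mathcal B_\sigma(r_1)$ and $e=(e_0,e_+,e_-)\in(\mathcal A_\sigma^e)^3$, the system
\begin{equation}\label{System}
\begin{aligned}
\widetilde{\mathcal L}v+\partial_pF^t\cdot\dot p+\dot\lambda\cos\Phi_1&=e_0,\\
b_\pm D_\pm X_\mp-\ell_\pm v-\partial_pc_\pm\cdot\dot p&=e_\pm
\end{aligned}
\end{equation}
has a unique solution with $v\in\mathcal A^e_\sigma$, $X_\pm$ odd and $\av{v\cos\Phi_1}=0$. It depends holomorphically on $(Z,\xi,e)$ and is real for real data. The variation \eqref{Variation} satisfies
\[\|\dot Z\|_{\sigma-\delta,5}\leq C\delta^{-9}\|e\|_\sigma\qquad(0<\delta<\sigma).\]
\end{proposition}

\begin{proof}
For even $w$ and $w_0$, the equation $D_+GD_-w=w_0$ is equivalent to
\[w-\av w=\widehat T_Gw_0,\qquad\text{where }\widehat T_Gw_0=T_Gw_0+\av{w_0}.\]
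Indeed, both equations force $\av{w_0}=0$, and $GD_-w$ and $G^{-1}D_+^{-1}w_0$ have mean zero because they are odd. The second line of \eqref{System} can be solved for $X_\mp$ exactly when $b_\pm^{-1}(e_\pm+\ell_\pm v+\partial_pc_\pm\cdot\dot p)$ has mean zero, and $X_\mp$ is then obtained by applying $D_\pm^{-1}$ to this function. In view of \eqref{Normal}, we put $v=e^{-\alpha}w$, and it suffices to invert the following operator on $\mathcal A_\sigma^e\times\C^3$:
\[
\mathcal K(w,\dot p,\dot\lambda)=
\begin{pmatrix}
w-\av w+\widehat T_G\big(hw+\rho^{-1}e^\beta(\partial_pF^t\cdot\dot p+\dot\lambda\cos\Phi_1)\big)\\[2pt]
\av{b_+^{-1}(\ell_+v+\partial_pc_+\cdot\dot p)}\\[2pt]
\av{b_-^{-1}(\ell_-v+\partial_pc_-\cdot\dot p)}\\[2pt]
\av{v\cos\Phi_1}
\end{pmatrix}.
\]
The scalar components are bounded functionals because $\sigma\geq\sigma_0/2$. By Lemma \ref{Fredholm}, $\mathcal K$ is holomorphic and uniformly Lipschitz in $(Z,\xi)$ for the operator norm. At the base point it is Fredholm of index zero, being a finite-rank perturbation of $(I+T_Gh)\oplus I$.

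We claim that it is injective there. Take an element of the kernel and regard $v$ as a function of $y$. Let $\dot U=\dot p\cdot\partial_pU_p$ at $p=0$. Differentiating $F(y,j^2U_p,p,0)=0$ gives $n^{-1}L\dot U+\partial_pF\cdot\dot p=0$. Hence
\[L(v-\dot U)+\dot\lambda n\cos\theta=0.\]
By Proposition \ref{Base}(ii), $\dot\lambda=0$ and $v=\dot U+c\cos\theta$. The coefficients of $\ell_\pm$ and $b_\pm$ depend only on $\phi$, so $\cos\theta$ contributes nothing to the second and third components of $\mathcal K$. The function $\ell_\pm\dot U+\partial_pc_\pm\cdot\dot p$ equals $\dot p\cdot\partial_p(n_p\pm\nu_p)$. Since $b_\pm=\mp2\nu$ and $dx_2=\nu\,d\phi/\bar\nu$, these two components equal $-\dot p_1/(2\bar\nu)$ and $\dot p_2/(2\bar\nu)$, by the definition of $p$. Thus $\dot p=0$, and the last component gives $c=0$.

So $\mathcal K$ is invertible at the base point for each $\sigma$, and by injectivity the inverses agree on their common domain. The norm of the inverse is a supremum of sums of exponentials in $\sigma$, hence convex in $\sigma$, and so it is bounded on $[\sigma_0/2,\sigma_0]$. A Neumann series now gives a uniformly bounded holomorphic inverse on $\mathcal B_\sigma(r_1)$ for small $r_1$. We obtain $\|v\|_\sigma+|\dot p|+|\dot\lambda|\leq C\|e\|_\sigma$. The formula for $X_\pm$ loses three derivatives, so $\|X_\pm\|_{\sigma-\delta,5}\leq C\delta^{-8}\|e\|_\sigma$. The derivatives of $V$ and $\Phi$ in \eqref{Variation} cost one more factor $\delta^{-1}$. Reality follows from uniqueness.
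\end{proof}

\section{The Newton Scheme and the Proof of the Main Theorem}\label{Newton}

\subsection{Solving the Modified Equation}

\begin{proposition}\label{IFT}
There are $r,C>0$ such that, for every admissible $R$ and every real $\xi=(p_3,\mu,t)$ with $|p_3|,|\mu|,|t|\leq r$, equation \eqref{Modified} has a real solution $(u,p_1,p_2,\lambda)$ with $u$ analytic on $\T$ and $(y,j^2u(y),p,\mu)\in\mathcal O$ for all $y\in\T$. The number $\lambda$ depends continuously on $\xi$, and
\begin{equation}\label{Expansion}
\Big|\lambda(\xi)-\frac{\mu\,p_3}{a_0^*}\Big|\leq C(\mu^2+|t|).
\end{equation}
\end{proposition}

\begin{proof}
We allow $\xi$ to be complex. Given $(Z,\xi)\in\mathcal B_\sigma(r_1)$, let $\dot Z$ be given by Proposition \ref{Inverse} with $e=-E(Z,\xi)$. By \eqref{dE},
\[E+dE[\dot Z]=\big(XE_0+(\mathcal L-\widetilde{\mathcal L})v,\ XE_+,\ XE_-\big).\]
Every term on the right is bilinear in $E$ and $(v,X)$. Taylor's formula therefore gives
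\[\|E(Z+\dot Z,\xi)\|_{\sigma-\delta}\leq C\delta^{-18}\|E(Z,\xi)\|_\sigma^2,\]
provided that $\sigma-\delta\geq\sigma_0/2$ and $(Z+\dot Z,\xi)\in\mathcal B_{\sigma-\delta}(r_1)$.

We iterate this step with $\sigma_j=\sigma_0(1+2^{-j})/2$, starting from $Z^{(0)}=Z_{p_3}$. The errors $\epsilon_j=\|E(Z^{(j)},\xi)\|_{\sigma_j}$ satisfy $\epsilon_0\leq C(|\mu|+|t|)$ and, for some constant $C_2>1$,
\[\|Z^{(j+1)}-Z^{(j)}\|_{\sigma_{j+1},5}\leq C_2^{j+1}\epsilon_j,\qquad \epsilon_{j+1}\leq C_2^{j+1}\epsilon_j^2.\]
By induction, for small $\xi$ we have $C_2^{j+2}\epsilon_j\leq(C_2^2\epsilon_0)^{2^j}$ and $\|Z^{(j)}-Z_*\|_{\sigma_j,5}\leq C|\xi|<r_1$. The iterates thus converge in $\|\cdot\|_{\sigma_0/2,5}$, uniformly on a polydisc independent of $R$. The limit $Z(\xi)$ is holomorphic and bounded, and $E(Z(\xi),\xi)=0$. For small real $\xi$ it is real, and $\Phi$ is an analytic diffeomorphism of $\T$, being $C^1$-close to \eqref{Explicit}. Then $u=V\circ\Phi^{-1}$ solves \eqref{Modified}.

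When $\mu=t=0$ the iteration is stationary, so $Z(p_3,0,0)=Z_{p_3}$ and $\lambda(p_3,0,0)=0$. Differentiate \eqref{Modified} in $\mu$ at such a real point. With $v=\partial_\mu u$, $\dot\lambda=\partial_\mu\lambda$, and $n,L$ taken at $p=(0,0,p_3)$, Lemma \ref{Recover} gives
\[Lv+n\,\partial_pF\cdot\partial_\mu p+(\dot\lambda n-n+1)\cos\theta=0.\]
The middle term depends only on $\phi$. The coefficient $v_1$ of $e^{i\theta}$ in $v$ therefore satisfies
\[2v_1''+4inv_1'+\dot\lambda n-n+1=0.\]
This says that $\psi=1-\dot\lambda-4iv_1'$ solves \eqref{Psi}. Taking the mean and using \eqref{LambdaDef}, we find $\dot\lambda=\Lambda/a_0$. Here $\Lambda=p_3$, and $a_0=a_0^*$ because $p_1=p_2=0$. Now \eqref{Expansion} follows from Cauchy's estimates on a smaller polydisc.
\end{proof}

\subsection{Excluding the Classical Examples}

\begin{lemma}\label{NotClassical}
Let $\Sigma$ be an embedded torus on which $\kappa_1>|\kappa_2|$, $\kappa_1=f(\kappa_2)$ and $f'(\kappa_2)>0$. Then $\Sigma$ is neither a tube nor a surface of revolution.
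\end{lemma}

\begin{proof}
The Gauss curvature of a torus in $\R^3$ takes both signs. Hence the range of $\kappa_2$ is an interval with $0$ in its interior, on which $f$ is positive and strictly increasing. Neither principal curvature is constant, so $\Sigma$ is not a tube.

Suppose that $\Sigma$ is a surface of revolution. Having no umbilics, it misses the axis. The principal curvature along the parallels vanishes on the highest parallel, so it is $\kappa_2$ everywhere, and the closed profile curve has curvature $\kappa_1>0$. Parametrize this curve by the angle $\vartheta$ between the outward normal and the radial direction. Then $\kappa_2$ has the sign of $\cos\vartheta$, and the height has differential $\cos\vartheta\,d\vartheta/\kappa_1$. Since the curve closes up,
\[\int_0^{2\pi}\Big(\frac1{f(\kappa_2)}-\frac1{f(0)}\Big)\cos\vartheta\,d\vartheta=0.\]
But the integrand is negative wherever $\cos\vartheta\neq0$.
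\end{proof}

\subsection{The Proof of Theorem \ref{Main}}
After a $C^1$-small change of $f_0$ and a dilation of $\R^3$, we may assume that $f_0$ is a polynomial with $f_0(0)=1$ and $f_0'(0)>0$. We may also assume that $\eta<f_0'(0)/2$. Define $\tau>0$ by $\tau^2f_0'(0)=3/4$, and fix $\eta_1>0$ with $4\eta_1(1+|I|)<\tau^2\eta$. By Lemma \ref{Recover}, we can choose $a^*$ and then $\mathcal O$ so that $|g_p'(Q)-3/4|\leq\eta_1/2$ for $|Q|\leq4$ and all $p$ occurring in $\mathcal O$.

Let $r$ be as in Proposition \ref{IFT}. Fix $\mu>0$, and then $t>0$, so small that
\[C(\mu^2+t)<\mu r/|a_0^*|.\]
By \eqref{Expansion}, $\lambda$ has opposite signs at $p_3=\pm r$, so it vanishes in between. We conclude:
\begin{equation}\label{Solvable}
\text{for every admissible $R$, $\ F+tR=0$ has a real-analytic solution $(u,p)$.}
\end{equation}

We now choose $R$. Let $\Pi_p$ be a Taylor polynomial of $g_p'-3/4$ at $Q=0$, of degree so high that the error on $|Q|\leq4$ is less than $\min(\eta_1/2,t/12)$, uniformly in $p$. Let $N$ be a large integer, and put
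\[\eps=\frac1{N\tau\mu},\qquad I_\eps=-(\eps\tau^2)^{-1}I.\]
By Mergelyan's theorem \cite[Theorem 20.5]{Rudin}, a continuous function on a compact subset of $\C$ with connected complement is a uniform limit of polynomials if it is holomorphic in the interior. We apply this on $\{|Q|\leq3\}\cup I_\eps$ to a continuous function with values in $[0,1]$ that equals $1$ on the disc and $0$ where $|Q|\geq4$. Replacing an approximating polynomial $\Psi$ by $(\Psi(Q)+\overline{\Psi(\bar Q)})/2$, we may take it real. If the approximation is good enough, the polynomials
\[W_p(Q)=g_p(0)+\int_0^Q\Psi\,\Pi_p\]
satisfy, uniformly in $p$,
\begin{equation}\label{Wp}
\big|W_p(Q)+\tfrac34Q-g_p(Q)\big|\leq\frac t2\ \text{ for }|Q|\leq3,\qquad |W_p'|\leq2\eta_1\ \text{ on }I_\eps.
\end{equation}
Define
\[f_p(\kappa)=f_0(\kappa)-\eps\,W_p\Big(-\frac\kappa{\eps\tau^2}\Big).\]
This is a polynomial in $\kappa$, holomorphic in $p$ and real for real $p$. We have $|f_p'-f_0'|\leq2\eta_1/\tau^2$ on $I$ and $f_p(0)-f_0(0)=O(\eps)$. Hence $\|f_p-f_0\|_{C^1(I)}<\eta$ for large $N$.

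By \eqref{PQ}, the surface \eqref{Graph} satisfies $\kappa_1=f_p(\kappa_2)$ exactly when $\widetilde F=0$, where
\[\widetilde F=P-\frac{1-f_0(-\eps\tau^2Q)}\eps-W_p(Q).\]
With $\eps$ held fixed, we regard $\widetilde F$ as a function on $\mathcal O$. For large $N$ it is holomorphic, real and invariant under the reflection, and $|Q|\leq3$ on $\mathcal O$. The fraction equals $\frac34Q+O(\eps)$. By \eqref{PQ} and \eqref{Wp}, we get $|\widetilde F-F|\leq t/2+O(\eps)$ on $\mathcal O$, with a constant independent of $\Psi$. So $R=(\widetilde F-F)/t$ is admissible for large $N$, and \eqref{Solvable} provides $u$ and $p$ with $\widetilde F=0$. Put $f=f_p$.

In the variables $(\theta,z)$, the function $u$ has period $2\pi$ in $\theta$ and period $\pi$ in $z$. The circle $\Gamma$ has radius $N/\tau$, so $z$ increases by $2\pi N$ along it, and the surface \eqref{Graph} closes up. The $2$-jet of $u$ is bounded independently of $N$. For large $N$ we therefore have $0<1+\eps u<2<N/\tau$, so the surface is a radial graph inside a tubular neighborhood of $\Gamma$. It is thus an embedded analytic torus $\Sigma$. Finally, $\kappa_1=1+O(\eps)$ and $\kappa_2=O(\eps)$. Hence $\kappa_1>|\kappa_2|$, $\kappa_2\in I$ and $f'(\kappa_2)>0$ for large $N$. Lemma \ref{NotClassical} completes the proof.\qed

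\section{Conclusion and Future Directions}

\subsection{Prescribed Relations}
The proof adjusts three parameters in the relation: two fix the rotation numbers and one removes the obstruction to bending. We do not know whether embedded tori exist for a relation given in advance, such as $\kappa_1-\kappa_2=1$. Nor does the argument give density in $C^2$, because the correction to $f_0$ varies on the scale $\eps$.

\subsection{Knotted Tori}
Our tori are unknotted, whereas tubes realize every knot type. It would be interesting to know whether the same is true of tori satisfying a hyperbolic relation. This would require bending along a curve of nonconstant curvature or torsion.

\appendix
\section{Badly Approximable Numbers}

The following fact is classical in the theory of the Lagrange spectrum \cite{CF}. We include the short proof because the constant matters.

\begin{lemma}\label{CF}
Every open interval contains uncountably many irrational numbers $\alpha$ with
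\begin{equation}\label{Bad}
\liminf_{m\to\infty}\ m\operatorname{dist}(m\alpha,\Z)>0.31.
\end{equation}
\end{lemma}

\begin{proof}
If $\alpha=[q_0;q_1,q_2,\dots]$, Perron's formula \cite{CF} states that the reciprocal of the left side of \eqref{Bad} is
\[\limsup_{i\to\infty}\big(q_i+[0;q_{i+1},q_{i+2},\dots]+[0;q_{i-1},\dots,q_1]\big).\]
Choose finitely many partial quotients so as to place $\alpha$ in the given interval, and continue with an arbitrary sequence of blocks $(1,1)$ and $(2,2)$. There are uncountably many such continuations. For large $i$, each of the two fractions is at most $3/4$, and it is at most $3/7$ if it begins with a $2$. Every $2$ has a neighbor equal to $2$. The upper limit is therefore at most $2+\frac37+\frac34=\frac{89}{28}$, and $\frac{28}{89}>0.31$.
\end{proof}

\end{document}
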